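\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Periods beyond the Weyl exponent]{Generalized periods of eigenfunctions on hyperbolic surfaces beyond the Weyl exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the normalized Fourier coefficients $a_n$, along a geodesic circle or a closed geodesic, of a Laplace eigenfunction with eigenvalue $\mu$ on a compact hyperbolic surface. Reznikov's mean value theorem gives $|a_n|^2\ll\sqrt\mu+|n|$. We prove $|a_n|^2\ll\sqrt\mu+|n|^{2/3-\delta_0}$ with an absolute constant $\delta_0>0$, and so pass the Weyl exponent $2/3$ with no arithmetic assumption. We also improve the known bounds for short sums of these coefficients, and for Fourier coefficients of cusp forms on general lattices. The proof combines representation theory with a form of Vinogradov's method for arbitrary separated sets in the plane.
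\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maass forms}
Throughout, $Y$ is a compact Riemann surface of curvature $-1$, and $\phi$ is a Maass form on $Y$, that is, an eigenfunction of the Laplacian. We assume that $\|\phi\|_{L^2(Y)}=1$ and that the eigenvalue $\mu$ is positive. The surface need not be arithmetic.

\subsection{Generalized periods}
Restrict $\phi$ to a geodesic circle or to a closed geodesic. The $n$th Fourier coefficient of the restriction is the product of an explicit special function and a number $a_n=a_n(\phi)$, which carries the global information. The normalization is recalled in Section~\ref{orbits}. The main result of Reznikov's paper \cite[Theorems A and B]{R1} is that, for both types of curves,
\begin{equation}\label{source}
\sum_{|n|\le T}|a_n|^2\le C\max\{T,\sqrt\mu\},\qquad T\ge1,
\end{equation}
with $C$ independent of $\phi$. He conjectured that $a_n\ll(\mu+|n|)^\eps$.

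The bound \eqref{source} has the right order in $T$, so the problem is to localize it. For a single coefficient it gives $|a_n|^2\ll\sqrt\mu+|n|$. For a fixed form and a circle, Reznikov later proved \cite{R2}
\begin{equation}\label{weyl}
\sum_{|n-T|\le T^{2/3}}|a_n|^2\ll_{\phi,\eps}T^{2/3+\eps}.
\end{equation}
The exponent $2/3$ corresponds to Weyl's bound for the zeta function. As far as we know, no smaller exponent has been obtained on a general surface for either type of curve, even for one coefficient of a fixed form. Our main result lowers this exponent and keeps the uniformity of \eqref{source}.

\begin{thmA}
There is an absolute constant $\delta_0>0$ with the following property. For any geodesic circle or closed geodesic on $Y$ there is a constant $C$ such that, for all $\phi$ and all $n$,
\begin{align}
|a_n(\phi)|^2&\le C\bigl(\sqrt\mu+|n|^{\frac23-\delta_0}\bigr),\label{A1}\\
|a_n(\phi)|^2&\le C\bigl(\mu+|n|^{\frac23-\frac1{1750}}\bigr).\label{A2}
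\end{align}
\end{thmA}

Thus the bound $|a_n|^2\ll\sqrt\mu$, which \eqref{source} gives for $|n|\le\mu^{1/2}$, persists beyond $|n|=\mu^{3/4}$. We also improve \eqref{weyl} on every interval which is shorter than $T^{2/3}$ by a power of $T$.

\begin{thmB}
Fix $\phi$ and a geodesic circle or a closed geodesic. For $1\le M\le T^{2/3}$ and $\eps>0$,
$$
\sum_{|\,|n|-T|\le M}|a_n|^2\ll_\eps T^{\frac23+\eps}\Bigl(\frac M{T^{2/3}}\Bigr)^{\frac1{5000}}.
$$
\end{thmB}

\subsubsection{Geodesic circles}
For a circle, $|a_n|=|a_n(y)|$ depends only on the center $y$. For a fixed form, Reznikov's conjecture holds in the sixth moment over $y$.

\begin{thmC}
Fix $\phi$. Then $\int_Y|a_n(y)|^6\,dy\ll_\eps(1+|n|)^\eps$. Consequently $a_n(y)\ll_{y,\eps}(1+|n|)^{1/6+\eps}$ for almost every $y$.
\end{thmC}

\subsubsection{Closed horocycles}
The proof of Theorem A applies equally to the expansion at a cusp.

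\begin{thmD}
Let $\G\subset PSL_2(\R)$ be any lattice containing $z\mapsto z+1$. Let
$$
\sum_{n\ne0}c_n\sqrt y\,K_{s-\frac12}(2\pi|n|y)e^{2\pi inx}\qquad\text{or}\qquad\sum_{n\ge1}c_nn^{\frac{w-1}2}e^{2\pi inz}
$$
be a fixed Maass cusp form, or a fixed holomorphic cusp form of even weight $w$, for $\G$. Then $c_n\ll|n|^{\frac13-\frac1{3500}}$.
\end{thmD}

\subsection{The method}
As in \cite{R1}, we lift the curve to a closed orbit in $X=\G\backslash PSL_2(\R)$ and evaluate its period functionals on a test vector in the line model. Write $|n|=MS$. Then $a_n$ is controlled by the values of an automorphic function of frequency $S$ on a translate of the orbit which has length $M$. This long orbit meets a two-dimensional transversal in about $M$ points. In mean square, these points are $M^{-1/2}$-separated.

Each of these points gives a translate of the test vector. If the translates are almost orthogonal, one obtains $|a_n|^2\ll S$. A typical scalar product has size $S^{-1/2}$. Taking absolute values therefore allows $M\le S^{1/2}$, and this gives the exponent $2/3$.

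To go further we use the oscillation of the scalar products. In suitable coordinates $(\alpha,\beta)$ on the transversal, their phase is close to $-S(\beta-\beta')^2/(\alpha-\alpha')$. We show that bilinear sums with such a phase cancel over \emph{arbitrary} separated sets (Key Lemma~\ref{key}). This is why no arithmetic information on $\G$ is needed.

Several ingredients are borrowed. Thickening an orbit and averaging over the group is the device of \cite{R1,Ve,RS}. Cutting into short arcs and solving a spacing problem is modelled on Bombieri--Iwaniec \cite{BI} and Jutila \cite{Ju}. The bilinear estimate follows Vinogradov's method (see \cite[\S8.5]{IK}) and uses a form of the double large sieve of \cite{BI}. Bourgain, Demeter and Guth \cite{BDG} observed that decoupling gives mean value theorems for separated real points. We use two decoupling theorems without proof, due to Bourgain--Demeter \cite{BD} and to Guo--Zorin-Kranich \cite{GZ}.

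\subsection{Remarks}

1. For fixed forms on general surfaces, nontrivial bounds weaker than the Weyl bound were also obtained by Venkatesh \cite{Ve} and by Reznikov--Su \cite{RS}; the latter paper treats all three types of coefficients. For circles and $\mu\le|n|^{2-\eps}$, a small power saving follows from the work of Chabert--Lefeuvre \cite{CL} on magnetic Laplacians. Their saving depends on the spectral gap of $Y$, whereas our exponents do not. The fourth moment analog of Theorem C is due to Bernstein and Reznikov \cite{BR2}; see also \cite{RS}.

2. In the setting of Theorem D, the exponent $1/3$ is due to Good \cite{Go} for holomorphic forms and to Bernstein--Reznikov \cite{BR1} for Maass forms. A dynamical approach giving the same exponent is in \cite{FFT}. Much stronger bounds are known for arithmetic lattices. For $GL(2)$ exponential sums and $L$-functions, the Weyl exponent has been passed by arithmetic methods; see \cite{HMQ,HMSS}.

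3. The conjecture $a_n\ll(\mu+|n|)^\eps$ remains open, and Theorem B falls short of the expected bound $MT^\eps$. We gain nothing when $|n|\ll\sqrt\mu$. In particular, we do not improve the bounds for $L^2$-norms of restrictions, for which see \cite{BS,Ma}. The numerical exponents have not been optimized.

\medskip
Section~\ref{reps} introduces the coefficients and the test vectors. In Section~\ref{max} we deduce Theorems A and D from an almost orthogonality statement, Proposition~\ref{orth}. Theorems B and C are proved in Section~\ref{six}. Section~\ref{stat} reduces Proposition~\ref{orth} to the Key Lemma, which is proved in Section~\ref{vino}.

\section{Representation theory and periods}\label{reps}

\subsection{Automorphic representations}
We write $e(y)=e^{2\pi iy}$ and $\hat f(\xi)=\int f(y)e(-\xi y)dy$. Let $G=PSL_2(\R)$, let $\G\subset G$ be a lattice, and give $X=\G\backslash G$ the measure induced by a Haar measure. For $s=\sigma+it$, let $V_s$ be the smooth principal series representation in the line model,
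$$
\pi(g)f(y)=\bigl((g^{-1})'(y)\bigr)^sf(g^{-1}y).
$$
The parameter of \cite{R1} is $\lambda=1-2s$. A Maass form with $\mu=s(1-s)$, $0<\sigma\le\frac12$, determines a continuous map $\nu:V_s\to C^\infty(X)$ with $\nu(\pi(g)f)(x)=\nu(f)(xg)$. It satisfies
\begin{equation}\label{unitary}
\|\nu(f)\|_{L^2(X)}^2\ll\int|\hat f(\xi)|^2|\xi|^{1-2\sigma}d\xi,\qquad f\in C_c^\infty(\R).
\end{equation}
Indeed, the left side is a continuous nonnegative Hermitian form invariant under translations, so it equals $\int|\hat f|^2dm$ for a measure $m$. Invariance under dilations makes $m$ a multiple of $|\xi|^{1-2\sigma}d\xi$ on each half-line, with no atom at $0$. If $\sigma=\frac12$ we take $\nu$ isometric, and the constant in \eqref{unitary} is independent of $\phi$. The forms with $\sigma\neq\frac12$ span a finite-dimensional space.

A holomorphic cusp form of even weight $w$ gives such a map with $s=1-w/2$. Its boundary distribution is a $\G$-invariant functional $I$ on $V_s$, and $\nu(f)(g)=I(\pi(g)f)$ lies in the corresponding discrete series subspace of $L^2(X)$; see \cite{Sc}. So \eqref{unitary} holds in this case too.

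Put $\tau=1+|s|$. Except in Section~\ref{six}, implied constants are independent of $t$.

\subsection{Closed orbits and coefficients}\label{orbits}
For $k\in\R$ put
$$
h^k_b=\exp\left(b\begin{pmatrix}0&1\\-k&0\end{pmatrix}\right),\qquad\vt_k(y)=\int_0^y\frac{du}{1+ku^2}.
$$
On the interval $U_k=\{1+ky^2>0\}$, the flow $h^k_b$ is locally the translation by $b$ in the coordinate $\vt_k$. By a \emph{closed orbit} we mean a pair $(x_0,\kappa)\in X\times\R$ with $x_0h_1^\kappa=x_0$. For such a pair write $h_b=h_b^\kappa$ and $\vt=\vt_\kappa$. For $n\ne0$ define $a_n$ by
\begin{equation}\label{defa}
\int_0^1\nu(f)(x_0h_b)e(-nb)\,db=|n|^{\frac12-\sigma}a_n\int f(y)\vt'(y)^{1-s}e(n\vt(y))\,dy
\end{equation}
for $f\in C_c^\infty(U_\kappa)$. To see that $a_n$ exists, write $f=F(\vt)(\vt')^s$. The left side is then a distribution in $F$ which transforms by a character under small translations. Hence it is a multiple of $\int F(u)e(nu)du$.

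This covers the three cases of the Introduction.

For $\kappa=\pi^2$, the group $\{h_b\}$ is conjugate to the rotation group, and every $x_0$ gives a closed orbit. It is a fixed right translate of the fibre of $X\to Y$ over a point $y$. Up to indexing and a constant factor, $|a_n|$ is the modulus of the coefficient of \cite{R1} for circles centered at $y$.

A closed geodesic of length $l$ gives two closed orbits with $\kappa=-l^2/4$. They correspond to the two arcs of $\mathbb P^1(\R)$ between the endpoints of a lift of the geodesic. Since \cite{R1} works with $PGL_2(\R)$, it uses the even combination of the two functionals. Its coefficient is therefore bounded by a constant times the sum of the numbers $|a_{\pm n}|$ for these two orbits.

A cusp of width one gives a closed orbit with $\kappa=0$. The numbers $|c_n|$ of Theorem D are a fixed multiple of $|a_n|$. For holomorphic forms this is immediate from $I=\sum c_nn^{(w-1)/2}e(ny)$. For Maass forms it follows from the uniqueness of Whittaker functionals, since the Fourier transform of $(1+y^2)^{-s}$ is a multiple of $|\xi|^{s-1/2}K_{s-1/2}(2\pi|\xi|)$.

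The factor $|n|^{1/2-\sigma}$ in \eqref{defa} equals $1$ for the principal series, which is the case treated in \cite{R1}. In the other cases it is the unitary normalization dictated by \eqref{unitary}. Complex conjugation interchanges $n$ and $-n$, so it suffices to consider $n<0$.

\subsection{Test vectors}
For $S>0$ and $\chi\in C_c^\infty(\vt_k(U_k))$ let
$$
v(S,k,\chi)=S^{\sigma-\frac12}\,\chi(\vt_k)\,(\vt_k')^s\,e(S\vt_k)\in C_c^\infty(U_k).
$$
Let $d_M=\operatorname{diag}(M^{-1/2},M^{1/2})$. Since $\vt_k(My)=M\vt_{M^2k}(y)$, we have
\begin{equation}\label{cov}
\begin{aligned}
\pi(h_b^k)v(S,k,\chi)&=e(-Sb)\,v(S,k,\chi(\cdot-b)),\\
\pi(d_M)v(S,k,\chi)&=M^{\frac12+it}\,v(MS,M^2k,\chi(M\cdot)).
\end{aligned}
\end{equation}
The first identity holds as long as the support stays in $\vt_k(U_k)$. We use it only for small $k$ and bounded supports.

Fix a smooth $\chi_0\ge0$ with integral $1$, supported in $[-\frac1{10},\frac1{10}]$. Then $|\hat\chi_0|\ge\frac12$ on $[-1,1]$. Let $M_0$ be a large constant depending on $\kappa$. For $M\ge M_0$ and $S\ge2$ put
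\begin{equation}\label{setup}
T=MS,\quad k=\kappa/M^2,\quad\Psi=\nu(v(S,k,\chi_0)),\quad x_b=x_0h_bd_M.
\end{equation}
By \eqref{defa} and \eqref{cov}, the $n$th Fourier coefficient of $b\mapsto\Psi(x_b)$ is
$$
a_n\,(|n|/T)^{\frac12-\sigma}M^{-\frac12+it}\,\hat\chi_0\bigl(-(T+n)/M\bigr).
$$
Hence, with $T$ an integer in the first inequality,
\begin{equation}\label{basic}
|a_{-T}|\ll M^{\frac12}\int_0^1|\Psi(x_b)|\,db,\qquad\sum_{|n+T|\le M}|a_n|^2\ll M\int_0^1|\Psi(x_b)|^2db.
\end{equation}

\section{Long orbits and maximal functions}\label{max}

\subsection{Geometric inequality}
We parametrize the lower triangular subgroup by $z=(\alpha,\beta)$, $\beta>0$, setting
$$
g_z^{-1}y=\frac{\beta^2y}{1-\alpha y}.
$$
The identity corresponds to $z_0=(0,1)$. We have $g_zg_{z'}=g_{z''}$ with $z''=(\alpha+\beta^2\alpha',\beta\beta')$. Let $Q(\rho)=\{|\alpha|\le\rho,\ |\beta-1|\le\rho\}$. In the notation \eqref{setup}, put
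$$
\delta=M^{-1/2},\qquad\mathcal B=\{g_zh_b^k:z\in Q(\delta),\ |b|\le1\},\qquad\Psi^*(x)=\sup_{g\in\mathcal B}|\Psi(xg)|.
$$
Then $\vol(\mathcal B)\asymp\delta^2$.

\begin{lem}\label{geom}
For $j=1,2$ we have $\int_0^1|\Psi(x_b)|^jdb\ll\|\Psi^*\|_{L^{2j}(X)}^j$.
\end{lem}

\begin{proof}
Let $\omega(x)=\vol(\mathcal B)^{-1}\int_0^1\#\{g\in\mathcal B:xg=x_b\}\,db$. For $F\ge0$, unfolding gives
\begin{equation}\label{unfold}
\int_XF\omega=\frac1{\vol(\mathcal B)}\int_0^1\int_{\mathcal B}F(x_bg^{-1})\,dg\,db.
\end{equation}
For $F=(\Psi^*)^j$ the right side is at least $\int_0^1|\Psi(x_b)|^jdb$. By the Cauchy--Schwarz inequality, it remains to show that $\|\omega\|_2\ll1$.

After conjugating $\G$, we may assume that $x_0$ is the identity coset. Taking $F=\omega$ in \eqref{unfold} gives
$$
\|\omega\|_2^2\ll\delta^{-2}\sum_{\gamma\in\G}|E_\gamma|,\qquad E_\gamma=\{(b,b')\in[0,1]^2:h_{-b}\gamma h_{b'}\in d_M\mathcal B^{-1}\mathcal Bd_M^{-1}\}.
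$$
Every element of $\mathcal B^{-1}\mathcal B$ is within $O(\delta)$ of a bounded upper unipotent matrix. So on $E_\gamma$, for one of the two lifts of $\gamma$ to $SL_2(\R)$, the matrix $g=h_{-b}\gamma h_{b'}$ satisfies
$$
g_{11},g_{22}=1+O(\delta),\qquad g_{12}=O(\delta^2),\qquad g_{21}=O(\delta^{-1}).
$$
We treat the two lifts separately. If $E_\gamma$ is not empty, then $\|\gamma\|\asymp1+|g_{21}|\ll\delta^{-1}$. Differentiation gives
$$
\frac{\partial g_{12}}{\partial b'}=g_{11},\qquad\frac{\partial(g_{11},g_{12})}{\partial(b,b')}=-g_{11}g_{21}-\kappa g_{12}g_{22}.
$$
The entries of $h_b$ are linear in a point of the conic $u^2+\kappa w^2=1$. By B\'ezout's theorem, the map $(b,b')\mapsto(g_{11},g_{12})$ takes each value at $O(1)$ regular points of $[0,1]^2$. The same holds for $b'\mapsto g_{12}$ with $b$ fixed.

The first derivative formula now gives $|E_\gamma|\ll\delta^2$. We use this for the $O(1)$ elements with $\|\gamma\|\le C$. For the other elements, if $C$ is large, the Jacobian has modulus $\asymp\|\gamma\|$ on $E_\gamma$, so $|E_\gamma|\ll\delta^3/\|\gamma\|$. A discrete subgroup has $O(r^2)$ elements of norm at most $r$. Therefore $\sum_\gamma|E_\gamma|\ll\delta^2$.
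\end{proof}

\subsection{Translates of a test vector}
Put
$$
\Theta_z(y)=\vt_k(g_z^{-1}y),\qquad\eta=t/S,\qquad\varphi(z,y)=\Theta_z(y)+\frac\eta{2\pi}\log\Theta_z'(y).
$$
Then
\begin{equation}\label{transl}
\pi(g_z)v(S,k,\chi)=S^{\sigma-\frac12}\chi(\Theta_z)(\Theta_z')^\sigma e(S\varphi(z,\cdot)).
\end{equation}
Set $\theta_1=1/775$. The following statement does not involve $\G$. It is proved in Sections~\ref{stat} and~\ref{vino}.

\begin{prop}\label{orth}
There are small absolute constants $c>0$ and $\theta_0\in(0,\theta_1]$ with the following property. Let $|k|,|\eta|,\rho\le c$ and $D\ge1$. Let $\theta=\theta_0$, or let $\theta=\theta_1$ and assume $|k|+\eta^2\ll1/S$. Let $A(z,y)$ be smooth on $Q(10\rho)\times\R$ and supported in $|y|\le3$, with $\partial_z^{\bi}\partial_y^lA\ll_{\bi,l}\rho^{-|\bi|}$. If the points $z_j\in Q(\rho)$ are $D/S$-separated and $(\rho S)^{3/2-\theta}\ll D^2$, then for all complex $c_j$
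$$
\int\Bigl|\sum_jc_jA(z_j,y)e(S\varphi(z_j,y))\Bigr|^2dy\ll\sum_j|c_j|^2.
$$
\end{prop}

\subsection{Maximal inequality}
This is our main technical result.

\begin{thm}\label{maxthm}
In the notation \eqref{setup}, suppose that $M_0\le M\le S^2$ and $S\ge\tau/c$. Let $\theta=\theta_0$, or let $\theta=\theta_1$ and assume $\tau^2\le S\le M^2$. Put
$$
D=\delta S,\qquad R=\min\{S,\ D^{4/(3-2\theta)}\}.
$$
Then $\|\Psi^*\|_{L^2(X)}^2\ll D^2/R$.
\end{thm}

\begin{proof}
By \eqref{cov} and the Sobolev inequality in $b$,
\begin{equation}\label{sob}
\Psi^*(x)\ll\int_{-1}^1\bigl(\Psi^\sharp_{\chi_0(\cdot-b)}(x)+\Psi^\sharp_{\chi_0'(\cdot-b)}(x)\bigr)db,
\end{equation}
where $\Psi_\chi=\nu(v(S,k,\chi))$ and $\Psi_\chi^\sharp(x)=\sup_{z\in Q(\delta)}|\Psi_\chi(xg_z)|$. So it suffices to estimate $\Psi_\chi^\sharp$ for $\chi$ in a bounded subset of $C_c^\infty([-2,2])$.

Note that $1\le D\le R\le S$. Let $\rho=\max\{\delta,cR/(10S)\}$, so that $\rho\asymp R/S$ and $10\rho\le c$. Take $\delta$-separated points $z_1,z_2,\ldots\in Q(10\rho)$ and numbers $c_j$ with $\sum|c_j|^2=1$. Put
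$$
F(y)=\sum_jc_j\chi(\Theta_{z_j}(y))\Theta_{z_j}'(y)^\sigma e\bigl(S\varphi(z_j,y)-S\varphi(z_0,y)\bigr).
$$
The function $SR^{-1}(\varphi(z,y)-\varphi(z_0,y))$ satisfies the derivative bounds imposed on amplitudes in Proposition~\ref{orth}. Hence, up to the unimodular factor $e(-S\varphi(z_0,y))$, each $R^{-l}F^{(l)}$ is a sum of the type considered there. This gives $\|F^{(l)}\|_2\ll_lR^l$, and so
$$
\int|\hat F(\xi)|^2(1+|\xi|/R)^{2l}d\xi\ll_l1.
$$

Fix $\chi_1\in C_c^\infty([-4,4])$ equal to $1$ on $[-3,3]$, and let
$$
f_\xi(y)=S^{\sigma-\frac12}\chi_1(y)e(S\varphi(z_0,y)+\xi y).
$$
By \eqref{transl}, $\sum c_j\pi(g_{z_j})v(S,k,\chi)=\int\hat F(\xi)f_\xi\,d\xi$. Apply $\nu$, use the Cauchy--Schwarz inequality, and take the supremum over $(c_j)$. We get
\begin{equation}\label{local}
\sum_j|\Psi_\chi(xg_{z_j})|^2\ll E(x):=\int|\nu(f_\xi)(x)|^2(1+|\xi|/R)^{-2l}d\xi.
\end{equation}
The right side does not depend on the points $z_j$. By \eqref{unitary}, $\|\nu(f_\xi)\|_2^2\ll(1+|\xi|/S)^{1-2\sigma}$. So $\int_XE\ll R$ if $l>1-\sigma$.

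Cut $Q(10\rho)$ by a grid of mesh $\delta$. For given $x$, choose in each cell a point where $|\Psi_\chi(xg_z)|$ is maximal. These points form four $\delta$-separated families. By \eqref{local} and the group law,
$$
\int_{Q(\rho)}\Psi_\chi^\sharp(xg_z)^2dz\ll\delta^2E(x).
$$
Integrating over $X$ gives $\rho^2\|\Psi_\chi^\sharp\|_2^2\ll\delta^2R$. Since $\rho\asymp R/S$, the theorem follows.
\end{proof}

\subsection{Proof of Theorems A and D}
Let $n=-T$. Suppose that $S\ge T^{2/(3+2\theta)}$ and put $M=T/S$. Then $D^2=S^3/T\ge S^{3/2-\theta}$, so $M\le S^2$ and $R=S$. If the remaining hypotheses of Theorem~\ref{maxthm} hold, then \eqref{basic} and Lemma~\ref{geom} give
\begin{equation}\label{final}
|a_n|^2\ll M\|\Psi^*\|_2^2\ll MD^2/S=S.
\end{equation}

For $T\ll\tau$, Theorem A follows from \eqref{source}. Otherwise take $\theta=\theta_0$ and $S=\max\{\tau/c,\,T^{2/(3+2\theta_0)}\}$. We may assume $M\ge M_0$, and \eqref{final} proves \eqref{A1}.

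Next take $\theta=\theta_1$ and $S=\max\{\tau^2/c,\,T^{2/(3+2\theta_1)}\}$. Note that
$$
\frac2{3+2\theta_1}=\frac23-\frac4{6981}<\frac23-\frac1{1750}.
$$
If $S\le T^{2/3}$, then $S\le M^2$ and \eqref{final} proves \eqref{A2}. If not, then $T^{2/3}\ll\tau^2\asymp\mu$, and \eqref{A2} follows from \eqref{A1}.

The proof of \eqref{final} did not use compactness of $X$. For a fixed cusp form and large $T$, the second choice of $S$ therefore proves Theorem D. \qed

\section{Sixth moments and short sums}\label{six}

In this section $X$ is compact and $\phi$ is fixed.

\subsection{The $L^6$-norm of a test vector}
We use the following theorem of Bourgain and Demeter \cite{BD}. Cover a compact smooth plane arc of nonzero curvature by boundedly overlapping arcs of length $\asymp1/K$. Suppose that $\hat F_j$ is supported within $K^{-2}$ of the $j$th arc. Then
\begin{equation}\label{BD}
\Bigl\|\sum F_j\Bigr\|_{L^6(\R^2)}\ll_\eps K^\eps\Bigl(\sum\|F_j\|_{L^6(\R^2)}^2\Bigr)^{1/2}.
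\end{equation}
The constant is uniform for small smooth perturbations of an arc of a parabola. We apply \eqref{BD} at a small scale and iterate, in the manner of \cite{BHS}. Here the rescaling is provided by the action of $G$.

\begin{prop}\label{L6}
For $S\ge1$, $|k|\le c$ and $\chi$ in a bounded subset of $C_c^\infty([-5,5])$, we have $\|\nu(v(S,k,\chi))\|_{L^6(X)}\ll_\eps S^\eps$.
\end{prop}

\begin{proof}
Let $\chi_1$ be as above. Call $a\ge0$ admissible if
$$
\bigl\|\nu\bigl(\chi_1(\vt_k)(\vt_k')^se(\xi\vt_k)\bigr)\bigr\|_6\ll(1+|\xi|)^{\frac12-\sigma+a}\qquad(\xi\in\R,\ |k|\le c).
$$
Some $a_0$ is admissible, because $\nu$ is continuous. Let $a\le a_0$ be admissible. Fourier inversion for $\chi$ gives
\begin{equation}\label{ind}
\|\nu(v(S,k,\chi))\|_6\ll S^a\|\chi\|_{C^N}
\end{equation}
for $\chi$ supported in $[-3,3]$, where $N$ depends only on $a_0$ and $\sigma$. By \eqref{cov} and a partition of unity, the same holds for $\chi$ supported in $[-5,5]$. It remains to show that arbitrarily small $a$ are admissible. We treat $\xi=S\to+\infty$; negative $\xi$ are treated in the same way.

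Let $K=S^{c'}$, where $c'>0$ is small in terms of $N$. Write $\chi_1=\sum_j\psi_j$ with $O(K)$ terms $\psi_j(u)=\tilde\psi_j(Ku-j)$, where the $\tilde\psi_j$ are bounded in $C_c^\infty([-1,1])$. For $z=z_0+\zeta/S$, the map $g_z^{-1}$ acts in the coordinate $u=\vt_k(y)$ by
$$
u\mapsto u+S^{-1}\zeta\cdot\Lambda(u)+O(|\zeta|^2S^{-2}),\qquad\Lambda(u)=\frac{(y^2,\,2y)}{1+ky^2}.
$$
The curve $\Lambda$ is close to a parabola. Put
$$
F_j(x,\zeta)=\nu\bigl(v(S,k,\psi_j\,e(\zeta\cdot\Lambda))\bigr)(x).
$$
For $|\zeta|\le K^3$ we have $\pi(g_z)v(S,k,\psi_j)=v(S,k,\psi_je(\zeta\cdot\Lambda)+r_j)$, where $\|r_j\|_{C^N}\ll K^C/S$ and $C=C(N)$. By \eqref{ind},
\begin{equation}\label{approx}
\bigl\|F_j(\cdot,\zeta)-\nu(v(S,k,\psi_j))(\cdot\,g_z)\bigr\|_{L^6(X)}\ll K^CS^{a-1}\qquad(|\zeta|\le K^3).
\end{equation}
For all $\zeta$, \eqref{ind} gives $\|F_j(\cdot,\zeta)\|_6\ll S^a(K+|\zeta|)^N$.

For fixed $x$, the Fourier transform of $F_j(x,\cdot)$ is a distribution supported on the arc $\Lambda(\operatorname{supp}\psi_j)$. Let $W\neq0$ be a Schwartz function with $\hat W$ supported in the unit disc. Apply \eqref{BD} to the functions $W(\zeta/K^2)F_j(x,\zeta)$, take the $L^6$-norm in $x$, and use Minkowski's inequality. The region $|\zeta|>K^3$ is negligible. In the remaining region we use \eqref{approx} and the $G$-invariance of the norm of $L^6(X)$. After division by $\|W(\cdot/K^2)\|_6$, this gives
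$$
\|\nu(v(S,k,\chi_1))\|_6\ll K^\eps\Bigl(\sum_j\|\nu(v(S,k,\psi_j))\|_6^2\Bigr)^{1/2}+K^{C+1}S^{a-1}.
$$

By \eqref{cov}, $v(S,k,\psi_j)$ is a $G$-translate of $v(S/K,k/K^2,\tilde\psi_j)$, multiplied by a number of modulus $K^{-1/2}$. So the first term is $\ll K^\eps(S/K)^a$. The second is $\ll S^{a-1/2}$ if $c'$ is small. Thus $\max\{(1-c')a+\eps,\ a-\frac12\}$ is admissible. Since $c'$ does not depend on $a$, iteration finishes the proof.
\end{proof}

\subsection{Proof of Theorem C}
Take $\kappa=\pi^2$ and $M=M_0$ in the first inequality of \eqref{basic}. Minkowski's inequality shows that the $L^6$-norm of $a_{-T}$, as a function of $x_0\in X$, is $\ll\|\Psi\|_6\ll T^\eps$. This is the first claim. It implies that $\sum_n|a_n(y)|^6(1+|n|)^{-1-\eps}$ is integrable in $y$, hence finite almost everywhere. This gives the second claim. \qed

\subsection{Proof of Theorem B}
We may assume that $T$ is large. Let $\theta=\theta_1$ and $M_1=T^{1-2/(3+2\theta)}$. Suppose first that $M_1\le M\le T^{2/3}$. Then Theorem~\ref{maxthm} applies with $S=T/M$, and $R=D^{4/(3-2\theta)}$.

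For bounded $\zeta$ we have $\pi(g_{z_0+\zeta/S})v(S,k,\chi)=v(S,k,\chi_\zeta)$, where $\chi_\zeta(u)$ has bounded derivatives in $(\zeta,u)$. By the Sobolev inequality in $\zeta$ and Proposition~\ref{L6}, the function $\sup_{z\in Q(1/S)}|\Psi_\chi(xg_z)|$ has $L^6$-norm $\ll S^\eps$. The set $\{g_z:z\in Q(\delta)\}$ is covered by $O(D^2)$ left translates of $\{g_z:z\in Q(1/S)\}$. In view of \eqref{sob}, we get $\|\Psi^*\|_6^6\ll D^2S^\eps$.

Now \eqref{basic}, Lemma~\ref{geom} and Theorem~\ref{maxthm} give
$$
\sum_{|n+T|\le M}|a_n|^2\ll M\|\Psi^*\|_4^2\le M\|\Psi^*\|_2^{1/2}\|\Psi^*\|_6^{3/2}\ll T^\eps MDR^{-1/4}.
$$
Put $L=T^{2/3}/M$, so that $D=L^{3/2}$. The right side is
$$
T^{2/3+\eps}L^{-\theta/(3-2\theta)}=T^{2/3+\eps}L^{-1/2323}.
$$
For $M=M_1$ we have $L=T^{2323/6981}$, and the bound is $T^{2/3-1/6981+\eps}$. By positivity this bound also holds for all $M\le M_1$. It is at most $T^{2/3+\eps}L^{-1/4654}$, because $L\le T^{2/3}$. \qed

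\section{Scalar products of test vectors}\label{stat}

\subsection{The key lemma}
For $p=(p_1,p_2)$ and $p'=(p_1',p_2')$ put
$$
\Phi_0(p,p')=-\frac{(p_2-p_2')^2}{p_1-p_1'},\qquad\Omega=\{(p,p')\in[-10,10]^4:|p_1-p_1'|\ge\tfrac1{10}\}.
$$
Norms of matrices are operator norms on $\ell^2$.

\begin{klem}\label{key}
There are absolute constants $c_1,\theta_0>0$ with the following property. Let $J,J'$ be squares of a fixed size with $2J\times2J'\subset\Omega$, and let $\Phi$ be a real function in a bounded subset of $C^\infty(2J\times2J')$. Let $r\ge1$. Let $P\subset J$ and $P'\subset J'$ be finite sets, each with at most $N$ points in any square of side $r^{-1/4}$. Then
$$
\bigl\|\bigl(e(r\Phi(p,p'))\bigr)_{p\in P,\,p'\in P'}\bigr\|\ll Nr^{\frac12-\theta}
$$
in each of the following cases:

{\rm(a)} $\theta=\theta_0$ and $\|\Phi-\Phi_0\|_{C^{26}}\le c_1$;

{\rm(b)} $\theta=\theta_1$ and $r(\Phi-\Phi_0)$ is bounded in $C^\infty$.
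\end{klem}

The trivial bound is $Nr^{1/2}$. We shall use two standard facts. Adding a \emph{separable} function $f(p)+f'(p')$ to the phase does not change the norm. Multiplying the entries by a function bounded in $C^\infty$ on a fixed box increases the norm by at most a bounded factor, as one sees from a Fourier expansion.

\subsection{Proof of Proposition~\ref{orth}}
We must bound the norm of the Gram matrix
$$
\mathcal G(z,z')=\int A(z,y)\overline{A(z',y)}\,e\bigl(S\varphi(z,y)-S\varphi(z',y)\bigr)dy,\qquad z,z'\in\{z_j\}.
$$
Partition the complement of the diagonal into products $J\times J'$ of dyadic squares of the same side $d$, which are not adjacent but have adjacent parents. Only $d\le2\rho$ occurs. The diagonal and the blocks with $d<1/S$ contain $O(1)$ entries in each row and column, so they contribute $O(1)$. For the other blocks put $r=Sd$. We claim that each has norm
\begin{equation}\label{block}
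\ll r^{-\theta}\bigl(1+r^{3/2}D^{-2}\bigr).
\end{equation}
For a given $d$, each square belongs to $O(1)$ blocks. So the proposition follows by summing \eqref{block} over dyadic $r$ with $1\le r\ll\rho S$.

Let $z_J$ be a corner of $J$, and write $z=z_J+dp$, $z'=z_J+dp'$. The phase is $r\psi$, where $\psi=(\varphi(z,y)-\varphi(z',y))/d$. This function is jointly smooth in $z_J,d,p,p',y,k,\eta$, up to $d=0$. The amplitude has bounded derivatives in $p,p',y$.

Suppose first that $k=\eta=0$. Put $W=\beta/(1-\alpha y)$ and $W'=\beta'/(1-\alpha'y)$. Then
$$
\partial_y\psi=\frac{W^2-W'^2}d=\frac{W+W'}{(1-\alpha y)(1-\alpha'y)}\cdot\frac{(\beta-\beta')-y(\beta\alpha'-\beta'\alpha)}d.
$$
The first factor is close to $2$. The second is affine in $y$, and its coefficient vector has size $\asymp1$. Cut $J$ and $J'$ into a bounded number of smaller squares. On the doubles of each resulting pair, we may then assume that one of the following holds.

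(i) $|\partial_y\psi|\gg1$ for $|y|\le3$.

(ii) $\psi$ has exactly one critical point in $|y|\le5$. It lies in $|y|\le4$ and is uniformly nondegenerate.

In case (ii) we have $W=W'$ at the critical point, and hence $\beta-\beta'=Wy(\alpha'-\alpha)$. This shows that $(p,p')\in\Omega$. It also shows that the critical value is $Wy(\beta-\beta')/d=\Phi_0(p,p')$.

Both alternatives are stable under the perturbation to $|k|,|\eta|\le c$, if $c$ is small. In case (i), integration by parts gives $\mathcal G\ll r^{-10}$. The block has $O(r^2)$ rows and columns, so \eqref{block} holds. In case (ii), stationary phase with parameters gives
$$
\mathcal G=r^{-1/2}A_r(p,p')\,e(r\Phi(p,p')),
$$
where $A_r$ is bounded in $C^\infty$ and $\Phi$ is the critical value of $\psi$. The function $\Phi$ depends smoothly on $k$ and $\eta$. At $k=\eta=0$, its derivative in $\eta$ is $(\pi d)^{-1}\log(W/W')$ evaluated at the critical point, which is zero. Hence
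$$
\Phi=\Phi_0+O(|k|+\eta^2)\quad\text{in }C^\infty.
$$
The points $p$ are $D/r$-separated, and so are the points $p'$. The Key Lemma therefore applies with $N\ll1+r^{3/2}D^{-2}$, and gives \eqref{block}. \qed

\section{Exponential sums over separated sets}\label{vino}

\subsection{A mean value bound}
In this section $x=(x_1,x_2)$ is a point of the plane, and $x^{\bi}=x_1^{i_1}x_2^{i_2}$. Fix an integer $L\ge1$ and put
$$
\cD_j=\{\bi\in\mathbb Z_{\ge0}^2:1\le|\bi|\le j,\ i_2\le L\},\qquad\cK_j=\sum_{\bi\in\cD_j}|\bi|,\qquad\gamma_j(x)=(x^{\bi})_{\bi\in\cD_j}.
$$
For a dyadic square $J\subset[0,1]^2$, the homothety $[0,1]^2\to J$ induces, through $\gamma_j$, an affine map of $\R^{\cD_j}$. Let $\mathcal U_j(J)$ be the image of the cube $[-2,2]^{\cD_j}$ under this map. If $J$ has side $\ell$, then $\mathcal U_j(J)$ contains a neighborhood of $\gamma_j(J)$ of radius $\gg\ell^j$.

We use the two-dimensional case of the theorem of Guo and Zorin-Kranich \cite[Theorem 1.1]{GZ}, in its affinely rescaled form. Let a dyadic square be cut into $K^2$ equal dyadic squares $J'$, and let $\hat f_{J'}$ be supported in $\mathcal U_j(J')$. If $2q\ge\cK_j$, then
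\begin{equation}\label{GZ}
\Bigl\|\sum_{J'}f_{J'}\Bigr\|_{2q}^{2q}\ll_\eps K^{4q-\cK_j+\eps}\cdot\frac1{K^2}\sum_{J'}\|f_{J'}\|_{2q}^{2q}.
\end{equation}

Fix integers $h\ge1$ and $q\ge3$ with $2q\ge\cK_h$. Let $m\ge1$ and $Z_1\ge\dots\ge Z_h\ge1$, and put
$$
H=\prod_{\bi\in\cD_h}\min\{m^{|\bi|},Z_{|\bi|}\}.
$$
Let $P\subset[-1,1]^2$ have at most $N$ points in any square of side $1/m$. Let $\mathfrak m$ be the measure which gives mass $1/(Nm^2)$ to each point of $P$. Its total mass is $O(1)$.

\begin{lem}\label{mean}
The set of $(x^{(1)},\dots,x^{(2q)})\in P^{2q}$ such that
$$
\Bigl|\sum_{a=1}^q\bigl((x^{(a)})^{\bi}-(x^{(q+a)})^{\bi}\bigr)\Bigr|\le Z_{|\bi|}^{-1}\qquad\text{for all }\bi\in\cD_h
$$
has $\mathfrak m^{\otimes2q}$-measure $\ll_\eps m^\eps/H$.
\end{lem}

\begin{proof}
Let $W_0$ be a real even Schwartz function such that $W_0(0)\ne0$ and $\hat W_0$ is supported in a small interval about $0$. Put
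$$
W(\xi)=\prod_{\bi\in\cD_h}W_0(\xi_{\bi}/Z_{|\bi|}),\qquad f_J(\xi)=W(\xi)\int_Je(\xi\cdot\gamma_h(x))\,d\mathfrak m(x).
$$
Majorize the given conditions by a product of Fej\'er kernels. This shows that the measure in question is $\ll\|f_{[-1,1]^2}\|_{2q}^{2q}/\|W\|_{2q}^{2q}$. By the triangle inequality and reflections, we may assume that $P\subset[0,1]^2$.

Let $m_j$ be the largest power of $2$ not exceeding $\min\{m,Z_j^{1/j}\}$, and let $m_{h+1}=1$. Then $m_1\ge\dots\ge m_{h+1}$. Let $J$ be a dyadic square of side $1/m_{j+1}$, and cut it into squares $J'$ of side $1/m_j$. Freeze the variables $\xi_{\bi}$ with $|\bi|>j$. In the other variables, the Fourier transform of $f_{J'}$ is supported within a small multiple of $1/Z_j\le m_j^{-j}$ of $\gamma_j(J')$. Here we use that the sequence $Z_j$ is nonincreasing. So the support lies in $\mathcal U_j(J')$. We may therefore apply \eqref{GZ} with $K=m_j/m_{j+1}$, and then integrate over the frozen variables.

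Do this for $j=h,h-1,\dots,1$. A square $J'$ of side $1/m_1$ has mass $O(m_1^{-2})$, so $\|f_{J'}\|_{2q}^{2q}\ll m_1^{-4q}\|W\|_{2q}^{2q}$. Altogether, with $\cK_0=0$,
$$
\frac{\|f_{[0,1]^2}\|_{2q}^{2q}}{\|W\|_{2q}^{2q}}\ll m^\eps\prod_{j=1}^h\Bigl(\frac{m_j}{m_{j+1}}\Bigr)^{-\cK_j}=m^\eps\prod_{j=1}^hm_j^{-(\cK_j-\cK_{j-1})}\asymp\frac{m^\eps}H.\qedhere
$$
\end{proof}

\subsection{A bilinear bound}
Let $P'$ and $\mathfrak m'$ be a second set and measure of the same kind. Let $\cE\supset\cD_h$ be a fixed finite set of exponents. Let $Y_{\bi}\ge1$, $\bi\in\cE$, be numbers with $Y_{\bi}\ge Z_{|\bi|}$ for $\bi\in\cD_h$. Put $V=\prod_{\bi\in\cE}Y_{\bi}$.

\begin{lem}\label{bil}
Let $B=(B_{\bi\bj})_{\bi,\bj\in\cE}$ be a real matrix with $B_{\bi\bj}\ll\min\{Y_{\bi},Y_{\bj}\}$. Let $\Delta>0$ be the modulus of one of its minors, of any order. Then
$$
\Bigl\|\Bigl(e\Bigl(\sum_{\bi,\bj}B_{\bi\bj}x^{\bi}x'^{\bj}\Bigr)\Bigr)_{x\in P,\,x'\in P'}\Bigr\|\ll_\eps Nm^{2+\eps}\Bigl(\frac V{H\sqrt\Delta}\Bigr)^{1/q^2}.
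$$
\end{lem}

\begin{proof}
Use the map $x\mapsto(x^{\bi})_{\bi\in\cE}$ to regard $\mathfrak m$ and $\mathfrak m'$ as measures on $\R^{\cE}$. Put $\Lambda=m^\eps V/(H\sqrt\Delta)$. We first claim that
\begin{equation}\label{dls}
\Bigl|\iint e(\xi\cdot B\xi')\,d\lambda(\xi)\,d\lambda'(\xi')\Bigr|\ll\Lambda
\end{equation}
for complex measures with $|\lambda|\le\mathfrak m^{*q}$ and $|\lambda'|\le\mathfrak m'^{*q}$.

Let $\psi$ be the uniform probability density on $\prod_{\bi}[-c_2/Y_{\bi},c_2/Y_{\bi}]$, where $c_2$ is a small constant. For $\xi,\xi'$ in a fixed cube we have $|\hat\psi(B\xi')|\ge\frac12$ and $|\hat\psi(B^t\xi)|\ge\frac12$. The integral does not change if we replace $\lambda$ by $\lambda*\psi$ and divide $\lambda'$ by $\hat\psi(B\xi')$. Then we do the same with the two variables interchanged. The integral becomes
$$
\iint F(\xi)F'(\xi')e(\xi\cdot B\xi')\,d\xi\,d\xi',\qquad|F|\le2\,\mathfrak m^{*q}*\psi,\quad|F'|\le2\,\mathfrak m'^{*q}*\psi.
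$$
Both functions are supported in a fixed cube. Since $\psi*\psi\ll V$, Lemma~\ref{mean} gives $\|F\|_2^2,\|F'\|_2^2\ll m^\eps V/H$. Freeze the coordinates outside the minor, apply Plancherel's theorem in the other coordinates, and use the Cauchy--Schwarz inequality in the frozen ones. This bounds the integral by $O(\Delta^{-1/2}\|F\|_2\|F'\|_2)$, and proves \eqref{dls}.

Now let $f$ be supported on a set $E$, with $|f|\le1$. Put $\mathcal Tf(\xi')=\int f(\xi)e(\xi\cdot B\xi')\,d\mathfrak m(\xi)$. Write $|\mathcal Tf|^q=\omega\,(\mathcal Tf)^q$ with $|\omega|=1$, and let $g(\xi)=\int\omega(\xi')e(\xi\cdot B\xi')\,d\mathfrak m'(\xi')$. By H\"older's inequality,
$$
\int|\mathcal Tf|^qd\mathfrak m'=\int g\,d(f\mathfrak m)^{*q}\le\mathfrak m(E)^{q-1}\Bigl(\int|g|^qd\mathfrak m^{*q}\Bigr)^{1/q}.
$$
The last integral has the form \eqref{dls}, with $|\lambda|=\mathfrak m^{*q}$ and $\lambda'=(\omega\mathfrak m')^{*q}$. Hence
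$$
\|\mathcal Tf\|_{L^2(\mathfrak m')}\ll\|\mathcal Tf\|_{L^q(\mathfrak m')}\ll\mathfrak m(E)^{1-1/q}\Lambda^{1/q^2}.
$$

Finally, let $\|f\|_{L^2(\mathfrak m)}=1$. Split $f$ according to the sets $\{|f|\le1\}$ and $\{2^j<|f|\le2^{j+1}\}$, $j\ge0$. The latter have measure at most $4^{-j}$. Since $q\ge3$, the series $\sum2^j4^{-j(1-1/q)}$ converges. So $\mathcal T$ has norm $\ll\Lambda^{1/q^2}$. The norm of the matrix is $Nm^2$ times that of $\mathcal T$.
\end{proof}

\subsection{Proof of the Key Lemma}

\subsubsection{Normal form}
Fix $(\bar p,\bar p')\in J\times J'$. Put $l=\bar p_1-\bar p_1'$ and $l_2=\bar p_2-\bar p_2'$, so that $|l|\asymp1$. Introduce affine coordinates by
$$
p=\bar p+(la,\ l_2a+lb),\qquad p'=\bar p'+(la',\ l_2a'+lb').
$$
Modulo separable functions, $\Phi_0=-l(b-b')^2/(1+a-a')$. Next put
$$
(u,w)=\frac{(a,b)}{1+a},\qquad(u',w')=\frac{(a',b')}{1-a'}.
$$
Then $1+a-a'=(1+a)(1-a')(1+uu')$, and a direct computation gives
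$$
\frac{(b-b')^2}{1+a-a'}=\frac{b^2}{1+a}+\frac{b'^2}{1-a'}+\frac{w^2u'-2ww'-uw'^2}{1+uu'}.
$$
So, near the base point and modulo separable functions,
\begin{equation}\label{normal}
\Phi_0=l\sum_{i\ge0}(-1)^i\bigl(2\,u^iw\cdot u'^iw'-u^iw^2\cdot u'^{i+1}+u^{i+1}\cdot u'^iw'^2\bigr).
\end{equation}

We may assume that $r$ is large. Let $\varrho$ be a negative power of $r$, to be chosen below. Cut $J$ and $J'$ into $O(\varrho^{-2})$ squares whose side is a small multiple of $\varrho$. For each pair of small squares, use the coordinates above based at their centers, and write $(u,w)=\varrho x$, $(u',w')=\varrho x'$. The points $x$ and $x'$ lie in $[-1,1]^2$. There are $O(N)$ of them in any square of side $1/m$, where $m=\varrho r^{1/4}$.

The norm of the whole matrix is $\ll\varrho^{-2}$ times the largest norm of a block. So if Lemma~\ref{bil} applies to each block, the whole matrix has norm
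\begin{equation}\label{whole}
\ll Nr^{\frac12+\eps}\Bigl(\frac V{H\sqrt\Delta}\Bigr)^{1/q^2}.
\end{equation}

\subsubsection{Case {\rm(a)}}
Take $\varrho=r^{-1/200}$, $h=L=200$, $\cE=\cD_h$ and $q=\cK_h$. Let all $Y_{\bi}$ and $Z_j$ be equal to $r$. By Taylor's formula, modulo separable functions and functions bounded in $C^\infty$,
$$
r\Phi=\sum_{\bi,\bj\in\cE}B_{\bi\bj}x^{\bi}x'^{\bj},\qquad B_{\bi\bj}=r\varrho^{|\bi|+|\bj|}\Phi_{\bi\bj}.
$$
Here the $\Phi_{\bi\bj}$ are the Taylor coefficients of $\Phi$ in $(u,w)$ and $(u',w')$.

Consider the rows and columns indexed by $(i,1)$, $0\le i\le12$. For $\Phi_0$, by \eqref{normal}, the corresponding matrix of Taylor coefficients is diagonal with entries $\pm2l$. If $c_1$ is small, its determinant for $\Phi$ therefore has modulus $\asymp1$. This gives a minor of $B$ with
$$
\Delta\asymp r^{13}\varrho^{182}=r^{12.09}.
$$
On the other hand $m\ge r^{1/5}$, and there are $j+1$ monomials of degree $j$. So
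$$
\frac VH=\prod_{\bi\in\cE}\max\{1,r/m^{|\bi|}\}\le\prod_{j=1}^4r^{(j+1)(1-j/5)}=r^6.
$$
Thus $V/(H\sqrt\Delta)\ll r^{-0.045}$, and \eqref{whole} proves (a) with $\theta_0=0.04/q^2$.

\subsubsection{Case {\rm(b)}}
We may assume that $\Phi=\Phi_0$. Put $K=r^{1/16}$ and $\varrho=1/K$, so that $m=K^3$. Take $L=2$ and $h=5$. The set $\cD_5$ has two exponents of degree $1$ and three of each degree $2,\dots,5$. So $\cK_5=44$, and we take $q=22$.

The terms of \eqref{normal} with $i\ge7$ contribute to $r\Phi_0$ a function of $(x,x')$ which is bounded in $C^\infty$. The other terms define a matrix $B$ on
$$
\cE=\{(i+1,0),\ (i,1),\ (i,2):0\le i\le6\}.
$$
It has exactly one nonzero entry in each row and each column. In the row or column $\bi$, this entry has modulus $\asymp Y_{\bi}$, where
$$
Y_{(i,1)}=K^{14-2i},\qquad Y_{(i+1,0)}=Y_{(i,2)}=K^{13-2i}.
$$
Taking the full determinant, we get $\Delta\asymp V=K^{56+49+49}=K^{154}$.

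Let $Z_j=K^{15-2j}$ for $1\le j\le5$. Then $Y_{\bi}\ge Z_{|\bi|}$ on $\cD_5$. The numbers $\min\{m^j,Z_j\}$ are $K^3,K^6,K^9,K^7,K^5$. Hence $H=K^{2\cdot3+3(6+9+7+5)}=K^{87}$, and
$$
\Bigl(\frac V{H\sqrt\Delta}\Bigr)^{1/q^2}\asymp K^{-10/484}=r^{-5/3872}.
$$
Since $5/3872>1/775$, the bound \eqref{whole} proves (b). \qed

\end{document}
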